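\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\Y}{\mathfrak{Y}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\code}{\operatorname{code}}
\newcommand{\Mult}{\operatorname{Mult}}
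\newcommand{\cin}{c_{\mathrm{start}}}
\newcommand{\cout}{c_{\mathrm{stop}}}

\begin{document}

\title{There is no generic separable $C^*$-algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the sense of Baire category, almost every separable unital commutative $C^*$-algebra is isomorphic to $C(2^\N)$. We show that this has no noncommutative counterpart. Every isomorphism class in the space of separable unital $C^*$-algebras is meager, and so is the set of algebras that embed into any given separable $C^*$-algebra. Thus $C^*$-algebras have no Fra\"\i ss\'e limit even in the weak sense, and there is no enforceable $C^*$-algebra. There is no generic stably finite $C^*$-algebra either.

The proof rests on a finitely generated $C^*$-subalgebra of the hyperfinite II$_1$-factor $\R$ whose relations run a counter machine, and still do so when they hold only approximately. The same algebra shows that $\R$ embeds into no norm ultraproduct of exact $C^*$-algebras. In particular, $\R$ is not quasidiagonal and amenable traces need not be quasidiagonal. It also yields two existentially closed $C^*$-algebras which are not elementarily equivalent.
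\end{abstract}

\maketitle

\section{Introduction}

One of the reasons for regarding the Cantor set as a canonical object is that it is generic: almost every compact subset of the Hilbert cube is homeomorphic to it. This can be said algebraically. A separable unital $C^*$-algebra is described by the norms of all $*$-polynomials in a generating sequence of contractions, and these descriptions form a compact metrizable space $\X$. Call an algebra \emph{generic} in a closed set $\Y\subseteq\X$ if its isomorphism class is comeager in $\Y$. Then $C(2^\N)$ is generic in the commutative part of $\X$. We ask whether $\X$ itself has a generic algebra. It would be a noncommutative Cantor set that does not depend on any choice of building blocks.

Generic objects are the subject of Fra\"\i ss\'e theory. The limit of a Fra\"\i ss\'e class is generic among the structures built from that class, but a generic structure exists under much milder assumptions. For countable structures the decisive one is the \emph{weak amalgamation property} \cite{KR, Kubis}. In our setting it reads as follows. Given a nonempty open set $O\subseteq\X$, a number $\ell$ and $\epsilon>0$, there should be a nonempty open set $V\subseteq O$ such that any two algebras $\B_1,\B_2$ from $V$ fit into a diagram
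\begin{equation}\label{wap}
\begin{tikzcd}[row sep=small]
 & \B_1 \arrow[dr, hook, dashed] & \\
\{X_1,\dots,X_\ell\} \arrow[ur] \arrow[dr] & & \D \\
 & \B_2 \arrow[ur, hook, dashed] &
\end{tikzcd}
\end{equation}
which commutes up to $\epsilon$. Here the solid arrows pick out the first $\ell$ generators.

Several $C^*$-algebras are known to be Fra\"\i ss\'e limits of restricted classes. Among them are the UHF-algebras and the Jiang--Su algebra \cite{Eagle, Masumoto}, and the AF-algebras with the Cantor property of Ghasemi and Kubi\'s \cite{GK}, which were proposed as noncommutative analogues of $C(2^\N)$. The class of all finitely generated $C^*$-algebras is too large to be a Fra\"\i ss\'e class, by a theorem of Junge and Pisier \cite{JP}. This does not exclude a generic algebra. The subalgebras of an ultrapower of the Cuntz algebra $\mathcal O_2$ form a class which is too large in the same sense, and $\mathcal O_2$ is generic in it.

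Goldbring \cite{Goldbring} studied generic operator algebras under the name \emph{enforceable}. Building on \cite{GS}, he showed that $\mathcal O_2$ is the enforceable $C^*$-algebra if and only if Kirchberg's embedding problem has a positive answer. A negative answer was recently announced in \cite{OpenAI}, where a full group $C^*$-algebra is constructed that has no unital embedding into an ultrapower of a nuclear $C^*$-algebra. This is the earlier result closest to ours, although we do not use it. It eliminates the natural candidate, and leaves the question whether some other algebra is generic.

For groups the corresponding question is settled by recursion theory. Miller \cite{Miller} found a nontrivial finitely presented group all of whose nontrivial quotients have unsolvable word problem, while Macintyre \cite{Mac-omit} showed that any one group with unsolvable word problem is generically omitted (see \cite{Hodges}). We follow this plan. The difficulty is that an open subset of $\X$ can impose a relation only up to a fixed error, and errors normally add up along a derivation. We need finitely many relations which have consequences at unbounded depth even when they are satisfied approximately.

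Property (T) provides the error correction. In Section \ref{T-sec} we measure by a number $e(\sigma,x)$ how far a finite-dimensional irreducible representation $\sigma$ of a Kazhdan group is from occurring in a tuple $x$. If $x$ is an approximate representation, this number is either small or large, uniformly in $\sigma$. In Section \ref{A-sec} we attach such a representation to each configuration of a counter machine, so that the instructions are performed by induction and restriction. We then build a finitely generated $C^*$-algebra $\A$, inside the hyperfinite II$_1$-factor $\R$, whose relations say that the set of occurring configurations is closed under the instructions. If the relations hold approximately, one step of the machine increases $e$ only moderately, and the gap then forces it to be small again (Proposition \ref{robust}). Hence every approximate solution determines a nonrecursive set of integers, which is unchanged by small perturbations. This gives our main result, proved as Theorem \ref{generic} and Corollary \ref{no-wap}.

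\begin{theorem}\label{main}
There is no generic separable unital $C^*$-algebra. More precisely:
\begin{itemize}
\item for every separable $C^*$-algebra $\D$, the algebras that embed into $\D$ form a meager subset of $\X$;
\item the weak amalgamation property \eqref{wap} fails;
\item there is no generic algebra among the stably finite $C^*$-algebras, nor among the $C^*$-algebras with a tracial state.
\end{itemize}
\end{theorem}

Since $\A$ lies in $\R$, we also obtain the following (Theorem \ref{R-thm} and Corollary \ref{R-cor}).

\begin{theorem}\label{main-R}
The hyperfinite {\rm II}$_1$-factor has a finitely generated unital $C^*$-subalgebra which admits no nonzero homomorphism into a norm ultraproduct of exact $C^*$-algebras. In particular, $\R$ is not quasidiagonal, and there is a separable $C^*$-algebra with a faithful amenable trace which is not quasidiagonal.
\end{theorem}

The last sentence answers two questions going back to Brown \cite{Brown} (see also \cite{STW}). We know of no earlier answer, although this area is moving quickly. In Section \ref{ec-sec} we prove the $C^*$-algebraic analogue of another theorem of Macintyre on groups \cite{Mac-ec}.

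\begin{theorem}\label{main-ec}
There are two separable existentially closed $C^*$-algebras which are not elementarily equivalent.
\end{theorem}

Several ingredients are old. Property (T) was used to keep finite-dimensional representations apart by Voiculescu \cite{Voiculescu}, Wassermann \cite{Wassermann} and in \cite{JP}. It is well known that its spectral gap persists for approximate representations; a quantitative form follows from \cite{Ozawa}. Counter machines were encoded in groups, in a different way, by Kharlampovich \cite{Kh}. What we add is the use of the gap to correct a computation after every step.

Finally, our method depends on the operator norm. The representations that carry the computation occupy projections of arbitrarily small trace, so we do not decide whether there is an enforceable II$_1$-factor.

\section{Preliminaries}

Unless we say otherwise, $C^*$-algebras are nonzero and unital, homomorphisms are unital $*$-homomorphisms, and group representations are unitary. We write $\|\cdot\|_2$ for the unnormalized Hilbert--Schmidt norm, and $0\in\N$. Our references for approximation properties and for property (T) are \cite{BO} and \cite{BHV}.

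\subsection{The space of $C^*$-algebras}
Let $\PP$ be the free unital $*$-algebra on $X_1,X_2,\dots$ over the field of complex algebraic numbers. Put $\PP_\infty=\bigcup_k M_k(\PP)$, with $\PP$ as the upper left corner. A $C^*$-algebra with a generating sequence of contractions defines a function $p\mapsto\|p\|$ on the countable set $\PP_\infty$. The functions that arise are exactly the $C^*$-seminorms with $\|1\|=1$ and $\|X_i\|\leq1$ for all $i$. Let $\X$ be the set of these functions, with the topology of pointwise convergence, and let $\B_\xi$ be the algebra described by $\xi\in\X$.

Since $\|p\|$ is at most the sum of the moduli of the coefficients of $p$, the space $\X$ is compact and metrizable. Restriction to $\PP$ is continuous and injective on $\X$, so the matrix norms do not affect the topology. We include them only for convenience.

An \emph{elementary condition} is a finite combination, using ``and'' and ``or'', of non-strict polynomial inequalities with real algebraic coefficients in the coordinates $\|p\|$, $p\in\PP_\infty$. A set $\Y\subseteq\X$ is \emph{effectively closed} if it is defined by a recursively enumerable list of elementary conditions. Besides $\X$ itself, we have two examples in mind.
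\begin{itemize}
\item The algebras with a tracial state. By the Hahn--Banach theorem they are defined by the conditions $\|1-\sum_i(p_iq_i-q_ip_i)\|\geq1$, where $p_i,q_i\in\PP$.
\item The stably finite algebras. They are defined by the conditions ``$\|1_k-p^*p\|\geq1$ or $\|1_k-pp^*\|\leq\|1_k-p^*p\|$'', where $p\in M_k(\PP)$.
\end{itemize}

\begin{lemma}\label{re}
Suppose $\Y\subseteq\X$ is effectively closed. The set of elementary conditions that hold at no point of $\Y$ is recursively enumerable.
\end{lemma}
\begin{proof}
List the conditions defining $\Y$, the axioms defining $\X$ and the above bounds on the coordinates. By Tychonoff's theorem, $\Theta$ holds at no point of $\Y$ if and only if $\Theta$, together with some finite part of this list, has no solution in real numbers. For each finite part this is decidable, by Tarski's theorem.
\end{proof}

\subsection{Counter machines}
A (nondeterministic) \emph{counter machine} has a finite set of states, $r$ counters and finitely many instructions. A \emph{configuration} is a tuple $c=(q,n_1,\dots,n_r)$, where $q$ is a state and $n_i\in\N$. An \emph{instruction} is a tuple $\iota=(q,q',i,\diamond)$ with $\diamond\in\{+,-,0\}$. It applies to the configurations with state $q$, provided that $n_i\geq1$ if $\diamond$ is $-$, and $n_i=0$ if $\diamond$ is $0$. It changes the state to $q'$ and adds $1$, $-1$ or $0$ to $n_i$, respectively. We write $c\to c'$ if some instruction turns $c$ into $c'$, and $c\to^*c'$ if a finite (possibly empty) sequence of instructions does.

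For every recursively enumerable $K\subseteq\N$ there is a counter machine which, started in its initial state with counters $(n,0,\dots,0)$, reaches its halting state if and only if $n\in K$, and then has all counters equal to zero \cite{Minsky}. We call it an \emph{acceptor} for $K$.

Fix disjoint recursively enumerable sets $K_+,K_-\subseteq\N$ which are \emph{recursively inseparable}: no recursive set contains $K_+$ and is disjoint from $K_-$. Note that $K_+$ is infinite.

\begin{lemma}\label{machine}
There is a counter machine with configurations $\cin$, $\cout$ and $c_n=(q_*,n,0,\dots,0)$, $n\in\N$, such that
\begin{enumerate}
\item $\cin\to^*c_n$ for every $n\in K_+$,
\item $c_n\to^*\cout$ if and only if $n\in K_-$,
\item $\cout$ cannot be reached from $\cin$.
\end{enumerate}
\end{lemma}
\begin{proof}
Starting with empty counters, the machine increments the first two counters together an arbitrary number of times. Then it runs an acceptor for $K_+$ on the counters $2,\dots,r$, with halting state $q_*$. From $q_*$, using new states, it runs an acceptor for $K_-$ on the counters $1,\dots,r$. Let $\cout$ be the halting configuration of the latter. Then (1) and (2) are clear, and (3) holds because $K_+\cap K_-=\emptyset$.
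\end{proof}

This machine is fixed from now on, and its set of states is identified with $\Z/N$. A configuration is \emph{safe} if $\cout$ cannot be reached from it. Thus $\cin$ is safe, successors of safe configurations are safe, and $c_n$ is safe exactly when $n\notin K_-$.

\section{Finite-dimensional representations of Kazhdan groups}\label{T-sec}

Let $\Gamma$ be a group with property (T) and a finite generating set $S$. There is a rational $\kappa>0$ such that, for every representation $\pi$ of $\Gamma$,
\begin{equation}\label{gap}
\sum_{s\in S}(1-\re\pi(s))\geq\kappa\quad\text{on the orthogonal complement of the fixed vectors.}
\end{equation}
In particular, the spectrum of this operator lies in $\{0\}\cup[\kappa,\infty)$.

\begin{definition}
Suppose $\sigma$ is a representation of $\Gamma$ on $\mathbb C^d$ and $x=(x_s)_{s\in S}$ is a tuple of contractions in a $C^*$-algebra $\B$. Let $e(\sigma,x)$ be the minimum of the spectrum of the positive element
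$$\sum_{s\in S}\big(1-\re(\overline{\sigma(s)}\otimes x_s)\big)\in M_d(\B).$$
\end{definition}

The following are immediate. In \eqref{ucp}, $\phi$ is a unital completely positive map.
\begin{gather}
|e(\sigma,x)-e(\sigma,y)|\leq\sum_s\|x_s-y_s\|,\label{lip}\\
e(\sigma,x)\leq e(\sigma,\phi(x)),\label{ucp}\\
e(\sigma,x)=2|S|-\Big\|\sum_s\big(1+\re(\overline{\sigma(s)}\otimes x_s)\big)\Big\|.\label{norm}
\end{gather}
If $\B$ acts faithfully on $H$, then $e(\sigma,x)$ is the infimum of
$$E(T)=\sum_{s}\big(1-\re\langle x_sT,T\sigma(s)\rangle\big)$$
over all operators $T\colon\mathbb C^d\to H$ with $\|T\|_2=1$. For such $T$ we have
\begin{equation}\label{energy}
\tfrac12\sum_s\|x_sT-T\sigma(s)\|_2^2\leq E(T)\leq\sum_s\|x_sT-T\sigma(s)\|_2 .
\end{equation}

The next lemma is an approximate Schur lemma, with a constant that does not depend on $d$.

\begin{lemma}\label{flat}
If $\sigma$ is irreducible and $\|T\|_2=1$, then
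$$\big\||T|-d^{-1/2}1\big\|_2^2\leq4E(T)/\kappa.$$
\end{lemma}
\begin{proof}
Write $T=W\rho$, where $\rho=|T|$ and $W$ is a partial isometry. The form $[a,b]=\Tr(\rho a\rho b^*)$ on $M_d$ is positive semidefinite, and $[a,a]\leq\|a\|^2$. Put
$$t_s=\re\langle x_sT,T\sigma(s)\rangle=\re[W^*x_sW,\sigma(s)].$$
By the Cauchy--Schwarz inequality,
$$\langle\sigma(s)\rho\sigma(s)^*,\rho\rangle=[\sigma(s),\sigma(s)]\geq t_s^2\geq2t_s-1.$$
Hence $\sum_s(1-\langle\sigma(s)\rho\sigma(s)^*,\rho\rangle)\leq2E(T)$. The fixed vectors of the conjugation representation on $M_d$ are the scalars. So \eqref{gap} gives $1-\beta^2\leq2E(T)/\kappa$, where $\beta=\langle\rho,d^{-1/2}1\rangle\in[0,1]$. Finally, $\|\rho-d^{-1/2}1\|_2^2=2(1-\beta)\leq2(1-\beta^2)$.
\end{proof}

\begin{lemma}\label{exact}
Suppose $x$ is a tuple of contractions in an exact $C^*$-algebra $\B$. The finite-dimensional irreducible representations $\sigma$ with $e(\sigma,x)<\kappa/10$ have bounded dimension.
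\end{lemma}
\begin{proof}
Let $\B\subseteq B(H)$. By exactness this inclusion is nuclear \cite[Section 3.9]{BO}. So there are $k$ and unital completely positive maps $\phi\colon\B\to M_k$ and $\psi\colon M_k\to B(H)$ with $\sum_s\|\psi\phi(x_s)-x_s\|<\kappa/40$. If $e(\sigma,x)<\kappa/10$, then \eqref{ucp} and \eqref{lip} give
$$e(\sigma,\phi(x))\leq e(\sigma,\psi\phi(x))<\kappa/8.$$
By Lemma \ref{flat} there is $T\colon\mathbb C^d\to\mathbb C^k$ with $\||T|-d^{-1/2}1\|_2^2<1/2$. The left side is at least $(d-k)/d$, because $T$ has rank at most $k$. Therefore $d<2k$.
\end{proof}

\section{A counter machine in the hyperfinite II$_1$-factor}\label{A-sec}

\subsection{The group}
Let $\Gamma_0$ be the group of $5\times5$ integer matrices
$$(a,b,t,g)=\begin{pmatrix}1&a&t\\0&g&b\\0&0&1\end{pmatrix},$$
where $g\in\SL_3(\Z)$, $a$ is a row, $b$ is a column and $t\in\Z$. The element $z=(0,0,1,1)$ is central.

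\begin{lemma}
$\Gamma_0$ has property {\rm(T)}.
\end{lemma}
\begin{proof}
The subgroups $\{(a,0,0,g)\}$ and $\{(0,b,0,g)\}$ are isomorphic to $\Z^3\rtimes\SL_3(\Z)$, which has property (T) \cite[Chapter 1]{BHV}. The commutator of $(a,0,0,1)$ and $(0,b,0,1)$ is $z^{ab}$, and $(a,b,t,g)=z^t(0,b,0,1)(a,0,0,g)$. So every element of $\Gamma_0$ is a product of six elements of these two subgroups. A unit vector which is sufficiently almost invariant is close to a fixed vector of each subgroup, and therefore every element of $\Gamma_0$ moves it by less than $1/2$. The vector of least norm in the closed convex hull of its orbit is then nonzero and fixed.
\end{proof}

Conjugation by $\operatorname{diag}(2,1,1,1,1)$ is the injective endomorphism
$$\theta(a,b,t,g)=(2a,b,2t,g)$$
of $\Gamma_0$. Its range has index $16$, and $\theta(z)=z^2$. By \emph{inducing $\pi$ along $\theta$} we mean inducing $\pi\circ\theta^{-1}$ from $\theta(\Gamma_0)$ to $\Gamma_0$.

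For $n\in\N$ let $\lambda_n=\exp(\pi i/2^n)$, a primitive root of unity of order $2^{n+1}$. Define a representation $\pi_n$ of $\Gamma_0$ on $\ell_2((\Z/2^{n+1})^3)$ by
$$\pi_n(a,b,t,g)\delta_y=\lambda_n^{ay+t}\delta_{gy+b}.$$
It has dimension $8^{n+1}$, and $\pi_n(z)=\lambda_n$.

\begin{lemma}\label{branch}
Each $\pi_n$ is irreducible and is contained in $\pi_{n+1}\circ\theta$. The representation obtained by inducing $\pi_n$ along $\theta$ contains $\pi_{n+1}$.
\end{lemma}
\begin{proof}
The operators $\pi_n(a,0,0,1)$ span the diagonal matrices and the operators $\pi_n(0,b,0,1)$ permute the basis transitively, so $\pi_n$ is irreducible. Since $\lambda_{n+1}^2=\lambda_n$, the map sending $\delta_y$ to the sum of $\delta_{y'}$ over the eight lifts $y'$ of $y$ intertwines $\pi_n$ with $\pi_{n+1}\circ\theta$. The last statement follows by Frobenius reciprocity.
\end{proof}

From now on
$$\Gamma=\Z/N\times\Gamma_0^r,$$
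which has property (T), and $S$ and $\kappa$ are as in Section \ref{T-sec}. Let $z_0$ be the generator $1$ of $\Z/N$. For $1\leq i\leq r$ let $z_i$ be the element $z$ of the $i$-th copy of $\Gamma_0$, and let $\theta_i$ be the endomorphism of $\Gamma$ which applies $\theta$ to that copy. For $q\in\Z/N$ let $\omega_q$ be the character of $\Z/N$ with $\omega_q(z_0)=\exp(2\pi iq/N)$.

To a configuration $c=(q,n_1,\dots,n_r)$ we assign the irreducible representation and the point of $\mathbb T^{r+1}$
$$\sigma_c=\omega_q\otimes\pi_{n_1}\otimes\dots\otimes\pi_{n_r},\qquad\chi_c=(\omega_q(z_0),\lambda_{n_1},\dots,\lambda_{n_r}).$$
A representation of $\Gamma$ has \emph{type} $c$ if $(z_0,\dots,z_r)$ acts by the scalars $\chi_c$. Thus $\sigma_c$ has type $c$, and the type of a nonzero representation is unique when it exists.

\subsection{The instructions}
We apply representations of $C^*(\Gamma)$ to matrices entrywise. If $F\colon C^*(\Gamma)\to M_k(C^*(\Gamma))$ is a homomorphism and $\sigma$ is a representation, we write $F\sigma$ for the representation $\gamma\mapsto\sigma(F(\gamma))$.

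\begin{lemma}\label{instr}
For each instruction $\iota$ there are $k\leq16$, a homomorphism $F_\iota\colon C^*(\Gamma)\to M_k(C^*(\Gamma))$ and an element $p_\iota\in M_k(C^*(\Gamma))$ such that the following hold for every configuration $c$ and every representation $\sigma$ of type $c$.
\begin{enumerate}
\item If $\iota$ does not apply to $c$, then $\sigma(p_\iota)=0$.
\item If $\iota$ turns $c$ into $c'$, then $\sigma(p_\iota)$ is the projection onto the largest subrepresentation of $F_\iota\sigma$ of type $c'$.
\item If $\iota$ turns $c$ into $c'$, then $F_\iota\sigma_c$ contains $\sigma_{c'}$, and $\dim\sigma_{c'}\geq\frac18\dim\sigma_c$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\iota=(q,q',i,\diamond)$. According to whether $\diamond$ is $0$, $-$ or $+$, take $\sigma$, $\sigma\circ\theta_i$ or the representation induced from $\sigma$ along $\theta_i$. Multiply it by the character $\omega_{q'-q}$ and call the result $F_\iota\sigma$. This operation comes from a homomorphism $F_\iota$, with $k=1$, $1$ or $16$. In the last case, choose representatives $\gamma_1,\dots,\gamma_{16}$ of the left cosets of $\theta_i(\Gamma)$. Up to the character, $F_\iota(\gamma)$ is the monomial matrix with entry $h$ in position $(j,j')$ whenever $\gamma\gamma_{j'}=\gamma_j\theta_i(h)$. Statement (3) follows from Lemma \ref{branch}.

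Let $J$ be the closed quarter circle from $1$ to $\sqrt{-1}$. Then $\lambda_0=-1$, while $\lambda_n\in J$ for $n\geq1$. So there is $f\in C(\mathbb T^{r+1})$ such that $f(\chi_c)=1$ if $\iota$ applies to $c$, and $f(\chi_c)=0$ otherwise. If $\diamond$ is $0$ or $-$, let $p_\iota=f(z_0,\dots,z_r)$. When $\iota$ applies, all of $F_\iota\sigma$ has type $c'$, so (1) and (2) hold.

If $\diamond$ is $+$, choose $f'\in C(\mathbb T)$ equal to $1$ on $J$ and to $0$ on $-J$, and let
$$p_\iota=(1_k\otimes f(z_0,\dots,z_r))\,F_\iota(f'(z_i)).$$
In $F_\iota\sigma$ the element $z_i^2=\theta_i(z_i)$ acts as $\lambda_{n_i}$. Hence the spectrum of $z_i$ is contained in $\{\pm\lambda_{n_i+1}\}$, and $f'(z_i)$ is the spectral projection for $\lambda_{n_i+1}$. When $\iota$ applies, the other $z_j$ act by the scalars prescribed by $c'$. Again (1) and (2) hold.
\end{proof}

\subsection{The algebra $\A$}
Let $\tau$ be the trace of $\R$, and put $\sigma_0=\sigma_{\cin}$ and $d_0=\dim\sigma_0$.

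\begin{proposition}\label{model}
There are $m\in\N$, a representation $\alpha\colon\Gamma\to U(\R)$, and rectangular matrices $v_0$ and $v_\iota$ over $\R$ (one for each instruction), such that for all $s\in S$
\begin{align}
v_0^*v_0&=1_{d_0}, & v_0\,(\sigma_0(s)\otimes1)&=(1_m\otimes\alpha(s))\,v_0,\label{rel0}\\
v_\iota^*v_\iota&=\alpha(p_\iota), & v_\iota\,(F_\iota\alpha)(s)&=(1_m\otimes\alpha(s))\,v_\iota.\label{rel1}
\end{align}
Moreover, $e(\sigma_c,\alpha)=0$ if $c$ is safe, and $e(\sigma_c,\alpha)\geq\kappa$ otherwise.
\end{proposition}
\begin{proof}
If $\sigma$ has a type, let $G_\iota\sigma$ be the restriction of $F_\iota\sigma$ to the range of $\sigma(p_\iota)$. Let $\Sigma$ be the smallest set of classes of irreducible representations which contains $\sigma_c$ for all safe $c$, and contains the irreducible summands of every $G_\iota\sigma$ whenever it contains $\sigma$. It is countable. By Lemma \ref{instr} its members are finite-dimensional and have safe types.

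Define a positivity-preserving operator $L$ on $\ell_1(\Sigma)$ by
$$(Lw)(\sigma')=\sum_\iota\sum_{\sigma\in\Sigma}w(\sigma)\Mult(\sigma',G_\iota\sigma)\frac{\dim\sigma'}{\dim\sigma},$$
where $\Mult$ denotes multiplicity. Its norm is at most $C$, where $C$ is $16$ times the number of instructions. Take a strictly positive $w_0\in\ell_1(\Sigma)$, and let $w$ be the multiple of $\sum_{j\geq0}(2C)^{-j}L^jw_0$ of total mass $1$. Then $w$ is strictly positive and $Lw\leq2Cw$. Choose $m\geq2C$ with $m\,w(\sigma_0)\geq d_0$.

Embed $\prod_{\sigma\in\Sigma}M_{\dim\sigma}$ normally into $\R$ so that the unit of the $\sigma$-th factor has trace $w(\sigma)$, and put $\alpha(\gamma)=(\sigma(\gamma))_{\sigma\in\Sigma}$. The last statement of the proposition follows from \eqref{gap}, because $\sigma_c\in\Sigma$ exactly when $c$ is safe.

The projection $\alpha(p_\iota)$ is the sum of the isotypic projections $P_{\sigma'}$, $\sigma'\in\Sigma$, of the corresponding subrepresentation of $F_\iota\alpha$. Let $Q_{\sigma'}$ be the isotypic projections of $1_m\otimes\alpha$. Then
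$$(\Tr\otimes\tau)(P_{\sigma'})\leq(Lw)(\sigma')\leq m\,w(\sigma')=(\Tr\otimes\tau)(Q_{\sigma'}).$$
On $P_{\sigma'}$ and on $Q_{\sigma'}$ the two representations are $\sigma'$ followed by a homomorphism of $M_{\dim\sigma'}$. Comparing the images of a minimal projection, and using matrix units, we obtain a partial isometry over $\R$ which intertwines them, has initial projection $P_{\sigma'}$ and has final projection below $Q_{\sigma'}$. Let $v_\iota$ be the strongly convergent sum of these partial isometries. The matrix $v_0$ is obtained in the same way from $d_0\leq m\,w(\sigma_0)$.
\end{proof}

\begin{definition}
Let $u^0$ be the finite tuple of contractions consisting of the elements $\alpha(s)$, $s\in S$, and the entries of $v_0$ and of all $v_\iota$. Let $\ell$ be its length, and let $\A=C^*(u^0)\subseteq\R$.
\end{definition}

Any $\ell$-tuple $u$ of contractions can be read in the same way as a tuple $x=(x_s)_{s\in S}$ followed by the entries of some matrices. We abbreviate $e(\sigma_c,x)$ to $e(c,u)$.

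\section{Approximate representations of $\A$}\label{robust-sec}

Given $p_1,\dots,p_l\in\PP$ in the variables $X_1,\dots,X_\ell$, define the \emph{defect} of an $\ell$-tuple $u$ by
$$\df(u)=\max_{i\leq l}\big(\|p_i(u)\|-\|p_i(u^0)\|\big)_+ .$$

\begin{proposition}\label{robust}
There are $p_1,\dots,p_l$ and $\delta>0$ such that every $\ell$-tuple $u$ of contractions with $\df(u)<\delta$, in any $C^*$-algebra, has the following properties.
\begin{enumerate}
\item $e(c,u)\notin[\kappa/10,\kappa/2]$ for every configuration $c$.
\item $e(\cin,u)<\kappa/10$ and $e(\cout,u)>\kappa/2$.
\item If $c\to c'$ and $e(c,u)<\kappa/10$, then $e(c',u)<\kappa/10$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose not. Then there are tuples $u^j$ of contractions in $C^*$-algebras $\B_j\subseteq B(H_j)$, all violating the same one of (1)--(3), such that $\limsup_j\|p(u^j)\|\leq\|p(u^0)\|$ for every polynomial $p$. Hence $u^0\mapsto(u^j)_j$ defines a homomorphism
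$$\Psi\colon\A\to\textstyle\prod_j\B_j/\bigoplus_j\B_j.$$
Denote the parts of $u^j$ by $x^j$, $v_0^j$ and $v_\iota^j$. The elements $x_s^j$ are asymptotically unitary and asymptotically satisfy each relation of $\Gamma$. We show that each of (1)--(3) holds for some $j$, which is a contradiction.

(1) Let $\sigma_j$ be any sequence of finite-dimensional representations of $\Gamma$. The sequences $(\overline{\sigma_j(s)}\otimes x_s^j)_j$ define a representation of $\Gamma$ in
$$\textstyle\prod_jM_{\dim\sigma_j}(\B_j)/\bigoplus_jM_{\dim\sigma_j}(\B_j).$$
Every cluster point of $e(\sigma_j,x^j)$ belongs to the spectrum of the operator in \eqref{gap} for this representation. Therefore
\begin{equation}\label{cluster}
\text{all cluster points of }e(\sigma_j,x^j)\text{ lie in }\{0\}\cup[\kappa,\infty).
\end{equation}
So (1) cannot fail for all $j$.

(2) The inequality $e(\cout,u^0)\geq\kappa$ says that a certain matrix over $\A$ dominates $\kappa$. Applying $\Psi$ gives $\liminf_je(\cout,u^j)\geq\kappa$. Next choose unit vectors $h_j\in H_j$ and define $T_j\colon\mathbb C^{d_0}\to\mathbb C^m\otimes H_j$ by $T_j\zeta=d_0^{-1/2}v_0^j(\zeta\otimes h_j)$. By \eqref{rel0},
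$$\|T_j\|_2\to1\quad\text{and}\quad\|(1_m\otimes x_s^j)T_j-T_j\sigma_0(s)\|_2\to0.$$
Since $e(\sigma,1_m\otimes x)=e(\sigma,x)$ for all $\sigma$ and $x$, \eqref{energy} gives $e(\cin,u^j)\to0$.

(3) Suppose (3) fails for all $j$. After passing to a subsequence, it fails for one and the same instruction $\iota$. Let $\sigma_j$ and $\sigma_j'$ be the representations assigned to the two configurations involved. Let $k$ be as in Lemma \ref{instr}, and write $v^j$ for $v_\iota^j$. We have $e(\sigma_j,x^j)<\kappa/10$, so $e(\sigma_j,x^j)\to0$ by \eqref{cluster}. We will show that $e(\sigma_j',x^j)\to0$.

Choose $T_j\colon\mathbb C^{\dim\sigma_j}\to H_j$ with $\|T_j\|_2=1$ and $E(T_j)\to0$. By \eqref{energy}, $\|x_s^jT_j-T_j\sigma_j(s)\|_2\to0$. As $x_s^j$ is asymptotically unitary, also $\|(x_s^j)^*T_j-T_j\sigma_j(s)^*\|_2\to0$. Put $\widetilde T_j=1_k\otimes T_j$. Then, for every fixed $k\times k$ matrix $p$ of $*$-polynomials in variables indexed by $S$,
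\begin{equation}\label{intertwine}
\|p(x^j)\widetilde T_j-\widetilde T_j\,p(\sigma_j)\|_2\to0.
\end{equation}
By Lemma \ref{instr} there are isometries $W_j$ with
$$(F_\iota\sigma_j)(s)W_j=W_j\sigma_j'(s)\quad\text{and}\quad\sigma_j(p_\iota)W_j=W_j.$$
Define $T_j'=v^j\widetilde T_jW_j$. The entries of $F_\iota(s)$ are scalar multiples of group elements, so $F_\iota(s)$ is given by a fixed matrix of $*$-polynomials. The second relation in \eqref{rel1} and \eqref{intertwine} therefore yield
\begin{equation}\label{new}
\|(1_m\otimes x_s^j)T_j'-T_j'\sigma_j'(s)\|_2\to0\qquad(s\in S).
\end{equation}

It remains to bound $\|T_j'\|_2$ from below. Given $\epsilon>0$, choose a matrix $p$ of $*$-polynomials whose value in $M_k(C^*(\Gamma))$ is within $\epsilon$ of $p_\iota$. Then $\|p(\sigma_j)W_j-W_j\|\leq\epsilon$, and the first relation in \eqref{rel1} gives $\limsup_j\|(v^j)^*v^j-p(x^j)\|\leq\epsilon$. Since $\|\widetilde T_j\|_2=\sqrt k$, it follows from \eqref{intertwine} that
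$$\limsup_j\|(v^j)^*v^j\widetilde T_jW_j-\widetilde T_jW_j\|_2\leq2\epsilon\sqrt k.$$
As $\epsilon$ was arbitrary, $\|T_j'\|_2^2-\|\widetilde T_jW_j\|_2^2\to0$. By Lemma \ref{flat} and Lemma \ref{instr}(3),
$$\|\widetilde T_jW_j\|_2=\|(1_k\otimes|T_j|)W_j\|_2=\Big(\frac{\dim\sigma_j'}{\dim\sigma_j}\Big)^{1/2}+o(1)\geq\frac1{\sqrt8}+o(1).$$
So we may normalize $T_j'$ in \eqref{new}, and \eqref{energy} gives $e(\sigma_j',x^j)\to0$.
\end{proof}

Fix $p_1,\dots,p_l$ and $\delta$ as in Proposition \ref{robust}.

\begin{definition}
A \emph{solution} is an $\ell$-tuple $u$ of contractions in a $C^*$-algebra such that $\df(u)<\delta$. Its \emph{code} is the set
$$\code(u)=\{n\in\N:e(c_n,u)<\kappa/10\}.$$
\end{definition}

Both notions are preserved by embeddings, and the solutions form an open set of tuples of contractions. The tuple $u^0$ is a solution, and $\code(u^0)=\N\setminus K_-$ by Proposition \ref{model}.

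\begin{corollary}\label{code}
Let $u$ be a solution in $\B$.
\begin{enumerate}
\item $K_+\subseteq\code(u)\subseteq\N\setminus K_-$. In particular, $\code(u)$ is not recursive.
\item If $u'$ is a solution in $\B$ and $\max_i\|u_i-u_i'\|\leq\kappa/(4|S|)$, then $\code(u')=\code(u)$.
\end{enumerate}
\end{corollary}
\begin{proof}
The set of configurations $c$ with $e(c,u)<\kappa/10$ contains $\cin$, is closed under $\to^*$ and does not contain $\cout$. Now (1) follows from Lemma \ref{machine}. For (2), use \eqref{lip} and Proposition \ref{robust}(1).
\end{proof}

\subsection{The hyperfinite II$_1$-factor is not quasidiagonal}

\begin{theorem}\label{R-thm}
No exact $C^*$-algebra contains a solution. Consequently, there is no nonzero homomorphism, unital or not, from $\A$ into a norm ultraproduct of (possibly nonunital) exact $C^*$-algebras.
\end{theorem}
\begin{proof}
The code of a solution contains the infinite set $K_+$, and $\dim\sigma_{c_n}\to\infty$. By Lemma \ref{exact} this is impossible in an exact algebra. Given a nonzero homomorphism from $\A$ into an ultraproduct of exact algebras $\B_j$, lift the image of the unit to projections $P_j\in\B_j$, and the image of $u^0$ to tuples $u^j$ of contractions in $P_j\B_jP_j$. For a set of $j$ in the ultrafilter, $P_j\neq0$ and $u^j$ is a solution in the exact algebra $P_j\B_jP_j$. This is a contradiction.
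\end{proof}

Recall that a separable $C^*$-algebra is \emph{MF} if it embeds, not necessarily unitally, into some $\prod_jM_{k_j}/\bigoplus_jM_{k_j}$. Separable quasidiagonal algebras are MF, and quasidiagonality passes to subalgebras.

\begin{corollary}\label{R-cor}
The algebra $\A$ is not MF, and $\R$ is not quasidiagonal. The trace $\tau|_\A$ is faithful and amenable, but not quasidiagonal.
\end{corollary}
\begin{proof}
A nonzero homomorphism from $\A$ into $\prod_jM_{k_j}/\bigoplus_jM_{k_j}$ remains nonzero in a suitable ultraproduct of the $M_{k_j}$, so there is none. A quasidiagonal trace on $\A$ would provide asymptotically multiplicative unital completely positive maps into matrix algebras, and hence such a homomorphism. The trace of $\R$ is amenable because $\R$ is injective, and amenability passes to restrictions \cite[Chapter 6]{BO}.
\end{proof}

\section{Generic $C^*$-algebras}\label{generic-sec}

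For $t\in\PP^\ell$ and $\xi\in\X$, let $t_\xi$ be the value of $t$ in $\B_\xi$.

\begin{lemma}\label{split}
Suppose $\Y\subseteq\X$ is effectively closed, $t\in\PP^\ell$, and $V$ is a nonempty relatively open subset of $\Y$ such that $t_\xi$ is a solution for every $\xi\in V$. Then $\xi\mapsto\code(t_\xi)$ is not constant on $V$.
\end{lemma}
\begin{proof}
Suppose it has the constant value $K$. By confining finitely many coordinates to closed rational intervals, we find an elementary condition $\Theta$ which defines in $\Y$ a nonempty subset of $V$. The matrices $\sigma_{c_n}(s)$ have algebraic entries which can be computed from $n$. Thus, by \eqref{norm}, the inequalities $e(c_n,t)\geq\kappa/2$ and $e(c_n,t)\leq\kappa/10$ are expressed on $V$ by elementary conditions which can be computed from $n$. Proposition \ref{robust}(1) gives
\begin{align*}
n\in K&\iff\text{no point of $\Y$ satisfies both $\Theta$ and }e(c_n,t)\geq\kappa/2,\\
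n\notin K&\iff\text{no point of $\Y$ satisfies both $\Theta$ and }e(c_n,t)\leq\kappa/10.
\end{align*}
By Lemma \ref{re}, both $K$ and its complement are recursively enumerable. So $K$ is recursive, contrary to Corollary \ref{code}(1).
\end{proof}

\begin{proposition}\label{omit}
Suppose $\Y\subseteq\X$ is effectively closed and $K\subseteq\N$. The set of $\xi\in\Y$ such that $\B_\xi$ contains a solution with code $K$ is meager in $\Y$.
\end{proposition}
\begin{proof}
For $t\in\PP^\ell$, let $O_t$ be the open set of those $\xi\in\Y$ for which $t_\xi$ is a solution whose entries have norm less than $1$. Let $Z_t=\{\xi\in O_t:\code(t_\xi)=K\}$. By \eqref{norm} and Proposition \ref{robust}(1), each statement $n\in\code(t_\xi)$ defines a relatively clopen subset of $O_t$. So $Z_t$ is closed in $O_t$. It has empty interior by Lemma \ref{split}, and is therefore nowhere dense in $\Y$. If $\B_\xi$ contains a solution with code $K$, we can approximate it by polynomials of norm less than $1$. By Corollary \ref{code}(2), $\xi$ then belongs to one of the countably many sets $Z_t$.
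\end{proof}

\begin{theorem}\label{generic}
Let $\Y\subseteq\X$ be effectively closed.
\begin{enumerate}
\item If some algebra from $\Y$ contains a copy of $\A$, then no algebra is generic in $\Y$. This applies to the stably finite algebras.
\item Suppose $\Y$ is either $\X$ or the set of algebras with a tracial state, and $\D$ is any separable, possibly nonunital, $C^*$-algebra. Then the set of $\xi\in\Y$ such that $\B_\xi$ embeds into $\D$, unitally or not, is meager in $\Y$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\Y^\circ$ be the set of $\xi\in\Y$ such that $\B_\xi$ contains a solution. It is the union of the sets $O_t$ above, so it is open in $\Y$. Let $\D$ be separable. Its nonzero projections $P$ fall into countably many Murray--von Neumann equivalence classes. In each corner $P\D P$ the solutions have only countably many codes, by separability and Corollary \ref{code}(2). Thus only countably many codes occur in algebras that embed into $\D$. By Proposition \ref{omit}, the set
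$$\{\xi\in\Y^\circ:\B_\xi\text{ embeds into }\D\}$$
is meager in $\Y$.

In (1) the open set $\Y^\circ$ is nonempty. By the Baire category theorem, the isomorphism class of $\D$ cannot be comeager in $\Y$. Note that $\A\subseteq\R$ is stably finite.

For (2) it is enough to see that $\Y^\circ$ is dense. Given $\xi\in\Y$ and $j\in\N$, consider the subalgebra of $\B_\xi\otimes_{\min}\A$ with the generating sequence
$$X_1\otimes1,\dots,X_j\otimes1,\ 1\otimes u^0_1,\dots,1\otimes u^0_\ell,\ 0,0,\dots$$
It contains a solution, and it has a tracial state if $\B_\xi$ has one. These points of $\Y^\circ$ converge to $\xi$ as $j\to\infty$.
\end{proof}

\begin{corollary}\label{no-wap}
There are a nonempty open set $O\subseteq\X$ and $\epsilon>0$ such that every nonempty open $V\subseteq O$ contains two algebras for which no diagram \eqref{wap} commutes up to $\epsilon$.
\end{corollary}
\begin{proof}
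Let $O$ be the set of points at which $(X_1,\dots,X_\ell)$ is a solution, and let $\epsilon=\kappa/(4|S|)$. By Lemma \ref{split}, this solution has different codes at two points of $V$. Now apply Corollary \ref{code}(2) in $\D$.
\end{proof}

Say that $\B$ has a \emph{computable presentation} if $\B\cong\B_\xi$, where the norms at $\xi$ of the polynomials with coefficients in $\mathbb Q(i)$ can be computed to any precision by an algorithm. Fox, Goldbring and Hart \cite{FGH} studied the following weakening of Kirchberg's embedding problem: is there an algebra with a computable presentation whose ultrapower contains all separable $C^*$-algebras? The answer is negative.

\begin{corollary}
If $\B$ has a computable presentation, then $\A$ does not embed into an ultrapower of $\B$.
\end{corollary}
\begin{proof}
Otherwise $\B=\B_\xi$ contains a solution, as in the proof of Theorem \ref{R-thm}. Since $\{\xi\}$ is effectively closed, this contradicts Proposition \ref{omit}.
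\end{proof}

\section{Existentially closed $C^*$-algebras}\label{ec-sec}

Consider finite systems of strict upper and lower bounds on the norms of matrices of $*$-polynomials, with parameters from a $C^*$-algebra $\E$ and with unknown contractions. The algebra $\E$ is \emph{existentially closed} if every such system which can be satisfied in a $C^*$-algebra containing $\E$ can be satisfied in $\E$. Every separable $C^*$-algebra embeds into a separable existentially closed one (see \cite{GS}). The next fact is also standard \cite{Goldbring}, and we include the proof for our space $\X$.

\begin{lemma}\label{ec}
The existentially closed algebras form a comeager subset of $\X$.
\end{lemma}
\begin{proof}
Let $W$ be a system with algebraic coefficients, rational bounds, parameters $X_1,\dots,X_k$ and $k'$ unknowns. Let $O_W$ be the open set of points at which $(X_{j+1},\dots,X_{j+k'})$ satisfies $W$ for some $j\geq k$. The points that lie on the boundary of no $O_W$ form a comeager set. Let $\xi$ be one of them, and suppose a tuple $b$ in an extension of $\B_\xi$ satisfies $W$. The algebras with generating sequences $(X_1,\dots,X_j,b,0,0,\dots)$ lie in $O_W$ and converge to $\xi$. Hence $\xi\in O_W$, and $W$ is satisfied in $\B_\xi$. General systems reduce to these by approximating their parameters by polynomials in the generators.
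\end{proof}

An existentially closed $\E$ always contains a solution, because $\E\subseteq\E\otimes_{\min}\A$. So Lemma \ref{ec} and Proposition \ref{omit} give a form of Theorem \ref{main} that does not mention the space $\X$.

\begin{corollary}
No existentially closed $C^*$-algebra embeds into all separable existentially closed $C^*$-algebras.
\end{corollary}

We finish by proving Theorem \ref{main-ec}. Below, $u$ and $w$ range over $\ell$-tuples of contractions and $v$ over contractions. Define a formula $\psi$ and a sentence $\varphi$ of continuous logic by
\begin{align*}
\psi(u,w)&=\inf_v\max\Big\{\|v^*v-1\|,\ \max_i\|v^*u_iv-w_i\|\Big\},\\
\varphi&=\inf_u\max\Big\{(\df(u)-\delta/2)_+,\ \sup_w\min\big\{(\delta/2-\df(w))_+,\ \psi(u,w)\big\}\Big\}.
\end{align*}
Informally, $\varphi=0$ says that some solution has every sufficiently good solution as an approximate compression.

\begin{theorem}
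There are separable existentially closed $C^*$-algebras $\E_1$ and $\E_2$ such that $\varphi$ has value $0$ in $\E_1$ and a positive value in $\E_2$.
\end{theorem}
\begin{proof}
Let $\U$ be the universal $C^*$-algebra generated by an $\ell$-tuple $u$ of contractions with $\df(u)\leq\delta/2$. It is nonzero, as it maps onto $\A$. Let $\E_1\supseteq\U$ be separable and existentially closed. It suffices to show that $\psi(u,w)=0$ for every $w$ in $\E_1$ with $\df(w)<\delta/2$.

For such $w$ there is a homomorphism $h\colon\U\to\E_1$ with $h(u)=w$. By extension of states, every representation of $\U$ is contained in the restriction of a representation of $\E_1$. Starting from a faithful representation $\rho_0$ of $\E_1$, choose representations $\rho_j$ of $\E_1$ such that $\rho_{j+1}|_\U$ contains $\rho_j\circ h$. For the faithful representation $\rho=\bigoplus_j\rho_j$ there is then an isometry $v$ with $v^*\rho(u_i)v=\rho(w_i)$ for all $i$. Since $\E_1$ is existentially closed, $\psi(u,w)=0$ in $\E_1$.

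By Lemma \ref{ec} and Proposition \ref{omit}, there is a separable existentially closed $\E_2$ in which no solution has code $\N\setminus K_-$. Fix $0<\epsilon<\min\{1,\delta/4,\kappa/(10|S|)\}$, and suppose that $\varphi<\epsilon$ in $\E_2$. Then $\E_2$ contains a solution $u$ such that $\psi(u,w)<\epsilon$ whenever $\df(w)<\delta/4$.

Let $n\notin K_-$. The inequalities $\df(w)<\delta/4$ and $e(c_n,w)<\kappa/10$ are satisfied by $1\otimes u^0$ in $\E_2\otimes_{\min}\A$, and hence by some $w$ in $\E_2$. Take a contraction $v$ witnessing $\psi(u,w)<\epsilon$. The isometry $v'=v|v|^{-1}$ is within $\epsilon$ of $v$, so $\|(v')^*u_iv'-w_i\|<3\epsilon$ for all $i$. By \eqref{ucp} and \eqref{lip},
$$e(c_n,u)\leq e(c_n,(v')^*uv')\leq e(c_n,w)+3\epsilon|S|<\kappa/2.$$
Proposition \ref{robust}(1) now gives $n\in\code(u)$. Together with Corollary \ref{code}(1), this shows that $\code(u)=\N\setminus K_-$, contrary to the choice of $\E_2$.
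\end{proof}

\end{document}
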